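# Large-data weak solutions for Hookean viscoelastic fluids, and non-uniqueness in the energy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions in the energy class for the compressible and incompressible Hookean viscoelastic systems on the two- and three-dimensional torus. The initial velocity and deformation may be arbitrarily large in $L^2$, and every adiabatic exponent $\gamma>1$ is allowed. There is no stress diffusion and no defect measure. The solutions satisfy the energy equality outside an arbitrarily short initial interval, on which the energy excess is arbitrarily small. For a dense set of data we construct infinitely many solutions satisfying the energy equality at all times.

## 1. Introduction

On $\mathbb T=\mathbb R^d/\mathbb Z^d$, $d\in\{2,3\}$, consider
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho v)=0,\\
&\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla P=\operatorname{div}S(v)+\beta^2\operatorname{div}(\rho FF^\top),\\
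&\partial_tF+v\cdot\nabla F=(\nabla v)F .
\end{aligned}\tag{1.1}
$$
Here $S(v)=2\nu Dv+\nu'(\operatorname{div}v)\mathrm{Id}$, where $Dv$ is the symmetric gradient, $\nu>0$, $2\nu+\nu'>0$ and $\beta>0$. We treat two cases together.

* **(C)** $P=\rho^\gamma$ with $\gamma>1$.
* **(I)** $\rho\equiv1$ and $P$ is a Lagrange multiplier. All velocities, and all test fields for the momentum equation, are divergence free.

We allow $F$ to be a $d\times r$ matrix with columns $F_k$. Viscoelasticity is the case $r=d$, with the natural constraints
$$
\rho\det F=1,\qquad \operatorname{div}(\rho F_k)=0,\qquad \operatorname{div}(\rho F_k\otimes F_l-\rho F_l\otimes F_k)=0. \tag{1.2}
$$
Case (I) with $r=1$ and $\operatorname{div}F=0$ is viscous non-resistive magnetohydrodynamics.

### Previous results

Near equilibrium, global strong solutions exist for (I) [2, 3] and for (C) [4, 5]. Their decay was studied by Hu–Wu [6] and Ishigaki [1]. Weak solutions under smallness assumptions were constructed by Hu–Lin [7], Hu [8] and Wang–Xin–Yuan [9].

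For large data the energy bounds the elastic stress only in $L^1$, which does not suffice to pass to the limit in approximations. Kalousek [10] obtained solutions of (I) with a defect measure in the momentum equation. Weak solutions are known for modified models, including the corotational model [11], the FENE model [12] and models with stress diffusion [13].

For (1.1) itself, large-data existence is stated as an open problem in [4] for (C), and in the recent paper [9] for (I). A 2016 preprint of Hu and Lin [14] claims Leray–Hopf solutions of (I) on $\mathbb R^2$ and leaves three dimensions open. We do not use it.

Non-uniqueness was proved by Chen–Liu [15] for a hypoviscous version of (I), and by Li–Qu–Zeng–Zhang [16] for (C). These constructions do not give $\nabla v\in L^2_{t,x}$ or the energy inequality.

### New results

Put $B=\beta\sqrt\rho\,F$ and $a(v,\varphi)=\int S(v):\nabla\varphi$, so that $a(v,v)\ge c\|\nabla v\|_2^2$. Define
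$$
U=\Big(\sqrt{\tfrac\rho2}\,v,\ \tfrac{B}{\sqrt2},\ \tfrac{\rho^{\gamma/2}}{\sqrt{\gamma-1}}\Big),\qquad
\mathcal E(t)=\|U(t)\|_2^2+\int_0^ta(v,v).
$$
In case (I) the last component of $U$ is omitted. Thus $\|U\|_2^2$ is the physical energy. We write $E_0=\|U_0\|_2^2$.

A *global weak solution* is a distributional solution of (1.1) with
$$
U\in C([0,\infty);L^2),\qquad \nabla v\in L^2_{\rm loc}([0,\infty);L^2),\qquad \inf\rho>0 .
$$
It follows that $v,F\in C([0,\infty);L^2)$. The term $v\cdot\nabla F$ means $\sum_j\partial_j(v^jF)-F\operatorname{div}v$.

Let $\mathcal D$ be the set of data with
$$
\rho_0>0,\qquad \rho_0^{\pm1}\in L^\infty,\qquad v_0,F_0\in L^2,\qquad F_0\ne0\ \text{a.e.}
$$
The last condition is automatic under (1.2). Put $T=BB^\top-\rho^\gamma\mathrm{Id}$ in case (C), and $T=BB^\top$ in case (I). A datum is an *equilibrium* if $v_0$ is constant and $\int T_0:\nabla\varphi=0$ for all test fields $\varphi$.

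**Theorem A (existence).** For every datum in $\mathcal D$ and every $\varepsilon>0$ there is a global weak solution with
$$
E_0\le\mathcal E(t)\le E_0+\varepsilon\quad(0\le t\le\varepsilon),\qquad \mathcal E(t)=E_0\quad(t\ge\varepsilon).
$$
Unless the datum is an equilibrium, there are infinitely many such solutions.

**Theorem B (non-uniqueness with energy equality).** For every datum $U_0$ in $\mathcal D$ and every $\varepsilon>0$ there is a finite-energy datum $U_1$, with $\|U_1-U_0\|_2\le\varepsilon$, that has infinitely many global weak solutions satisfying $\mathcal E(t)=\|U_1\|_2^2$ for all $t\ge0$.

In both theorems $v\in C((0,\infty);W^{1,p})$ for every $p<\infty$, and each constraint in (1.2) that holds for $U_0$ holds at all times. In particular, Leray–Hopf solutions of the unforced system are not unique, even in two dimensions and with energy-norm data arbitrarily close to the rest state.

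We do not prove that *every* datum has a solution obeying the exact energy inequality on $(0,\varepsilon)$ as well. We also treat only periodic domains.

### Method

The proof has two parts.

First, we add a dry friction whose dissipation potential is approximately $\delta\|Dv\|_\infty$. Its stress has $L^1$ norm at most $\delta$, yet it forces $\int\|Dv\|_\infty\,dt\lesssim E_0/\delta$. This yields global approximate solutions with bi-Lipschitz flow.

Second, we cancel the remaining stress by deforming thin layers of material. Applying $2m$ successive shears of size $M$ stretches a layer by $M^{2m}$. On layers of volume $M^{-4m}$ this creates an elastic stress of order one in $L^1$, while the velocity gradient has $L^p$ norm $O(M^{1-4m/p})$. Viscosity therefore does not obstruct the construction.

The iteration, and the device producing the data in Theorem B, follow De Lellis–Székelyhidi [17]. Convex integration was used as an existence method by Wiedemann [18]. Concentrated building blocks come from [19, 20]. Perturbing a frozen-in field by diffeomorphisms was developed for ideal MHD in [21, 22]. The pairing of stress defects with $\|Dv\|_\infty$ is familiar from relative-energy arguments and energy-variational solutions; see [23].

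## 2. Preliminaries

### Flows

Write $\Lambda(t)=\|Dv(t)\|_\infty$. Call $v$ *tame* on $[0,t_*]$ if $v\in L^1_{t,x}$ and $\int_0^{t_*}\Lambda<\infty$. Korn's inequality gives $\|\nabla v\|_p\le C_p\Lambda$ for $p<\infty$. Also
$$
|(v(x)-v(y))\cdot(x-y)|\le\Lambda|x-y|^2.
$$
Hence a tame field has a unique flow $X$, bi-Lipschitz with constant $\exp\int\Lambda$. Given a datum in $\mathcal D$, define
$$
(\rho\circ X)\det\nabla X=\rho_0,\qquad F\circ X=\nabla X\,F_0. \tag{2.1}
$$

**Lemma 1.** Suppose $v_n\to v$ in $L^1(0,t_*;W^{1,1})$ and $\int_0^{t_*}\Lambda_n$ is bounded. Then $v$ is tame, $\rho_n^{\pm1}$ are uniformly bounded, and $(\rho_n,F_n)\to(\rho,F)$ in $C([0,t_*];L^2)$.

*Proof.* Tameness follows from Fatou's lemma. By Korn's inequality and interpolation, $v_n\to v$ in $L^1_tL^\infty_x$. Since
$$
\partial_t|X_n-X|\le\Lambda|X_n-X|+\|v_n-v\|_\infty,
$$
the flows and their inverses converge uniformly. They are uniformly bi-Lipschitz, so composition with them converges strongly on $L^p$ for $p<\infty$. In particular, $\nabla v_n\circ X_n\to\nabla v\circ X$ in $L^1_{t,y}$.

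Suppose first that the $v_n$ are smooth. Along a subsequence, for a.e. $y$, the coefficients of the linear ODE $\partial_t\nabla X_n=(\nabla v_n\circ X_n)\nabla X_n$ converge in $L^1_t$. Its solutions therefore converge uniformly in $t$. Bounded convergence gives $\nabla X_n\to\nabla X$ in $C_tL^p$.

Applied to mollifications, this shows that the ODE holds for every tame field. The same argument therefore works for general $v_n$. Now use (2.1). ∎

By approximation, (2.1) solves the first and third equations of (1.1).

The last two constraints in (1.2) say that $\int\rho\,d\varphi(F_k)=0$ and $\int\rho\,d\omega(F_k,F_l)=0$ for all smooth functions $\varphi$ and one-forms $\omega$. So all three constraints are invariant under (2.1) for smooth $X$. They are also closed under $L^2$ convergence of $U$ when the densities are bounded below. Every construction below therefore preserves them.

Let $W=\|U\|_2^2-\frac12\int\rho|v|^2$ be the stored energy. For smooth $v$, (2.1) gives $W'=\int T:Dv$.

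### The residual

Define
$$
\|f\|_*=\inf\{\|g\|_1+\|R\|_1:\ f=g+\operatorname{div}R,\ R=R^\top\}.
$$
In case (I), this and similar identities are understood against divergence-free test fields.

If $g$ has mean zero and $\Delta u=g$, then $g=\operatorname{div}(2Du-(\operatorname{div}u)\mathrm{Id})$. This inverse divergence has order $-1$ and an integrable kernel, so it is compact on $L^1$. Consequently:

* **(N1)** $\|f\|_*\le C\|f\|_{H^{-1}}$.
* **(N2)** If $f$ has mean zero, then $f=\operatorname{div}R$ with $R$ symmetric and $\|R\|_1\le C\|f\|_*$.
* **(N3)** A sequence that is bounded in $L^1$ and tends to zero in distributions tends to zero in $\|\cdot\|_*$.

With $\dot v=v_t+v\cdot\nabla v$, the *residual* is
$$
\mathcal R=\rho\dot v-\operatorname{div}(S(v)+T).
$$
Its mean is $\frac d{dt}\int\rho v$.

A *motion* on a time interval is a triple $(\rho,v,F)$ such that $v$ is smooth, $\rho$ and $F$ are transported by $v$ as in (2.1), the state at each time lies in $\mathcal D$, and $\mathcal R$ has mean zero. Then $\mathcal R$ is continuous in time for $\|\cdot\|_*$. A motion *starts from* $U_0$ at time $0$ if $U(t)\to U_0$ in $L^2$ as $t\downarrow0$ and $\nabla v\in L^2_{t,x}$ near $t=0$.

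Replacing $X$ by $X+b(t)$ translates all fields, adds $b'$ to $v$, and adds $\rho b''$ to $\mathcal R$. We call this *recentring*, and use it to remove the mean of $\mathcal R$.

## 3. Global approximate solutions

**Proposition 2.** Let $C_*,\varepsilon>0$. From every datum in $\mathcal D$ there starts a motion on $(0,\infty)$ with $\inf\rho>0$ such that $e_*=\mathcal E+C_*\|\mathcal R\|_*$ satisfies
$$
e_*(0+)=E_0,\qquad e_*\le E_0+\varepsilon.
$$
If the datum is not an equilibrium, one can also arrange $\sup_{t\ge\varepsilon}e_*(t)<E_0$.

### 3.1. Smoothing

**Lemma 3.** Let $v$ be tame on $[0,t_*]$, with mean-zero residual and
$$
v\in C([0,t_*];L^2)\cap L^2_tH^1\cap C((0,t_*];W^{1,4}),\qquad v_t\in L^\infty_{\rm loc}((0,t_*];L^2).
$$
Let $\omega$ be nondecreasing with $0<\omega(t)<t$. Then there is a motion on $(0,t_*]$, starting from the same datum, whose velocity is a trigonometric polynomial at each time, and which satisfies
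$$
\|\tilde U-U\|_2+|\tilde{\mathcal E}-\mathcal E|\le\omega(t),\qquad \int_0^t\tilde\Lambda\le\int_0^t\Lambda+\omega(t),
$$
$$
\|\tilde{\mathcal R}(t)\|_*\le\operatorname*{ess\,sup}_{[t-\omega(t),t]}\|\mathcal R\|_*+\omega(t).
$$
If $v$ is already such a motion on $(0,s)$, it can be left unchanged up to any given time $s'<s$.

*Proof.* Take a locally finite smooth partition of unity $(\chi_k)$ on $(0,t_*]$ with compact supports. Let $v_k$ be $v$ convolved with a Fejér kernel in space and a backward mollifier in time. Put $\tilde v=\sum\chi_kv_k$. The kernels are probability densities, which gives the bound for $\tilde\Lambda$ when their scales are small.

As the scales tend to zero, the following hold locally uniformly in time. We have $\tilde v\to v$ in $W^{1,4}$ and $\sum\chi_k'v_k\to0$, and $\tilde v_t$ stays bounded in $L^2$. Moreover, the difference between $\rho\,\partial_tv_k$ and the time mollification of $\rho v_t$ tends to zero in $\|\cdot\|_*$. Indeed, it is bounded in $L^1$, and it tends to zero against each test field $\varphi$ because $\rho\varphi\in C_tL^2$. So (N3) applies.

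The other terms of $\mathcal R$ are continuous in time. Hence, if $\rho,F$ are kept unchanged, the new residual is as close as we wish to an average of the old one over slightly earlier times.

Replacing $\rho,F$ by the fields transported by $\tilde v$ changes the residual by at most
$$
\|\tilde\rho-\rho\|_2\|\tilde v_t+\tilde v\cdot\nabla\tilde v\|_2+\|\tilde T-T\|_1.
$$
By Lemma 1, this error and the change in $U$ are as small as required on $[2^{-j-1}t_*,2^{-j}t_*]$ once $\tilde v-v$ is sufficiently small in $L^1(0,2^{-j}t_*;W^{1,1})$. Each $\chi_k$ meets only finitely many of the intervals $(0,2^{-j}t_*)$. All these conditions, and the corresponding ones for the dissipation integral, can therefore be met simultaneously.

The mean of $\tilde{\mathcal R}$ is likewise as small as we wish. Remove it by recentring with $b(0)=b'(0)=0$. For the last assertion, take $v_k=v$ on the initial part of a suitable partition. ∎

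### 3.2. A Galerkin system with friction

Let $\mathcal V_N$ be the space of trigonometric vector fields of degree at most $N$, divergence free in case (I). Let $P_N$ be Fourier truncation.

By Bernstein's inequality, $|Dv|\ge\frac34\|Dv\|_\infty$ on a ball of radius $c/N$ for $v\in\mathcal V_N$. So we can fix $q=q(N)\ge2$, with $q=O(\log N)$, such that $\|Dv\|_\infty\le2\|Dv\|_q$ on $\mathcal V_N$. For $0<\kappa\le1$ put
$$
\mathcal N(v)=\big\|(\kappa^2+|Dv|^2)^{1/2}\big\|_q,\qquad
\sigma=\mathcal N^{1-q}(\kappa^2+|Dv|^2)^{q/2-1}Dv .
$$
The function $\mathcal N$ is smooth and convex on $\mathcal V_N$, with differential $\varphi\mapsto\int\sigma:\nabla\varphi$. Hölder's inequality and convexity give
$$
\|\sigma\|_1\le1,\qquad \int\sigma:\nabla v\ge\mathcal N-\kappa,\qquad \Lambda/2\le\mathcal N\le\kappa+\Lambda .
$$

Let $a_\ell(v,\varphi)=a(v,(1-\ell^2\Delta)\varphi)$. We solve
$$
\int\rho\dot v\cdot\varphi+a_\ell(v,\varphi)+\int(\delta\sigma+\bar T):\nabla\varphi=0\qquad(\varphi\in\mathcal V_N), \tag{3.1}
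$$
with $v(t)\in\mathcal V_N$ and $\rho$ transported by $v$. The nonnegative nondecreasing functions $\delta(t),\ell(t)$ and the symmetric stress $\bar T$ are specified below. For those choices, (3.1) is an ODE for $(v,X,\delta)$ in $\mathcal V_N\times C^1\times\mathbb R$. Its solution is smooth after the initial time and continues as long as $\|v\|_2$ is bounded.

Write $u=v_t$, $f=\operatorname{div}\bar T$ and $G=\frac12a_\ell(v,v)+\delta\mathcal N$.

**Lemma 4.** With constants depending only on the viscosities and on bounds for $\rho^{\pm1}$ and $\|v\|_2$,
$$
\frac d{dt}\frac12\int\rho|v|^2+a_\ell(v,v)+\delta(\mathcal N-\kappa)\le\int f\cdot v, \tag{3.2}
$$
$$
G'+c\|u\|_2^2\le C\|f\|_2^2+C\mathcal N^2+\delta'\mathcal N+2\frac{\ell'}\ell G, \tag{3.3}
$$
$$
\begin{aligned}
\frac d{dt}\frac12\int\rho|u|^2+\delta'\frac{d\mathcal N}{dt}\le{}& C(1+\mathcal N)^6\big(1+\|u\|_2^2+\ell^{-1}G^{1/2}\|u\|_2\big)\\
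&+C\|\bar T_t\|_2^2+2(\ell'/\ell)^2G .
\end{aligned}\tag{3.4}
$$
There is an absolute constant $C_0$ such that, if $\ell\le1$ and $N\ge C_0\ell^{-4}$, then
$$
\|\rho\dot v-\operatorname{div}(S(v)+\bar T)\|_*\le2\delta+C\ell(\|u\|_2+\mathcal N+\|f\|_2). \tag{3.5}
$$

*Proof.* Testing (3.1) with $v$ gives (3.2).

Next we prove
$$
\int|v|^2|\nabla v|^2\le C\int|v|^2|Dv|^2. \tag{3.6}
$$
Split $\nabla v=\mathsf D+\mathsf A$ into its symmetric and antisymmetric parts. Integrating $\operatorname{div}\big(|v|^2(v\cdot\nabla v-v\operatorname{div}v)\big)$ gives
$$
\int|v|^2|\mathsf A|^2+2|\mathsf Av|^2=\int|v|^2\big(|\mathsf D|^2-(\operatorname{tr}\mathsf D)^2\big)+2|\mathsf Dv|^2-2(v\cdot\mathsf Dv)\operatorname{tr}\mathsf D .
$$
This proves (3.6), so $\|v\cdot\nabla v\|_2\le C\mathcal N$. Testing (3.1) with $u$ now gives (3.3).

For (3.4), differentiate (3.1) in time, test with $u$, and use $\rho_t=-\operatorname{div}(\rho v)$. The Hessian of $\mathcal N$ contributes a nonnegative term, which we drop. We obtain
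$$
\begin{aligned}
\frac d{dt}\frac12\int\rho|u|^2+a_\ell(u,u)+\delta'\frac{d\mathcal N}{dt}\le{}&-\int\rho v\cdot\nabla\big(|u|^2+(v\cdot\nabla v)\cdot u\big)-\int\rho\,u\cdot(Dv)u\\
&-2\ell\ell'a(\nabla v,\nabla u)-\int\bar T_t:\nabla u .
\end{aligned}
$$
Use $\|v\|_\infty+\|\nabla v\|_4\le C(1+\mathcal N)$ and $\|\nabla^2v\|_2\le C\ell^{-1}G^{1/2}$. Absorbing the derivatives of $u$ into $a_\ell(u,u)$ gives (3.4).

Finally let $K=P_N(1-\ell^2\Delta)^{-1}$. The kernel of $(1-\ell^2\Delta)^{-1}$ is positive with mass one. Its part with frequencies above $N$ has $L^2$ norm at most $C\ell^{-2}N^{-1/2}\le1$. Hence $\|K\sigma\|_1\le2$. Also $\|(1-K)g\|_{H^{-1}}\le C\ell\|g\|_2$. Testing (3.1) with $K\varphi$ gives
$$
\rho\dot v-\operatorname{div}(S(v)+\bar T)=\delta\operatorname{div}K\sigma+(1-K)(\rho\dot v-f).
$$
Now (N1) proves (3.5). ∎

### 3.3. The initial layer

We first construct a motion on some interval $(0,t_*]$, starting from the datum, with $\int_0^{t_*}\Lambda<\infty$ and $\|\mathcal R(t)\|_*\to0$ as $t\downarrow0$.

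In (3.1) take $v(0)=P_Nv_0$ and
$$
\kappa=1,\qquad \delta'=\mathcal N,\quad\delta(0)=0,\qquad \ell=t^m,\qquad \bar T=e^{t^{1/5}\Delta}T_0,
$$
where $m$ is a large integer. For $t\le1$ we have $\delta\ge t$, $\|f\|_2\le Ct^{-1/4}$ and $\|\bar T_t\|_2\le Ct^{-2}$.

Since $\int_0^t\Lambda\le2\delta$, a bound on $\delta$ bounds $\rho^{\pm1}$. A continuity argument in (3.2) therefore gives
$$
\frac12\int\rho|v|^2+\frac{\delta^2}2+\int_0^ta_\ell(v,v)\le\frac12\int\rho_0|P_Nv_0|^2+Ct^{3/4} \tag{3.7}
$$
on $[0,t_*]$, with $t_*$ and $C$ independent of $N$ and $m$. In particular $\int_0^{t_*}G\le C$.

Choose $s\in[t/4,t/2]$ with $G(s)\le C/t$. In (3.3) we have $\delta'\mathcal N=\mathcal N^2\le(\delta'/\delta)G$, and $\delta(t)/\delta(s)\le C/t$. Gronwall's inequality gives
$$
\sup_{[t/2,t]}(G+\mathcal N)+\int_{t/2}^t\|u\|_2^2\le C_mt^{-k_1}.
$$
In (3.4) we have $\delta'\,d\mathcal N/dt=\frac12(\mathcal N^2)'$. Integrate from a time in $[t/2,t]$ at which $\|u\|_2^2$ is at most its average. This gives
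$$
\|u(t)\|_2^2\le C_mt^{-k_2}\ell(t)^{-1}.
$$
The exponents $k_1,k_2$ do not depend on $m$, and no constant depends on $N$. Fix $m$ so large that the right side of (3.5) is at most $2\delta+Ct$.

Let $N\to\infty$. Locally in $(0,t_*]$, the velocities are bounded in $L^\infty_tH^2\cap W^{1,\infty}_tL^2$ and the functions $\delta$ are uniformly Lipschitz. Along a subsequence, $\delta$ converges locally uniformly and $v$ converges locally in $C_tW^{1,4}$. By (3.7), $v$ also converges in $L^1(0,t_*;H^1)$. Lemma 1 applies, and $\rho\dot v$ converges weakly in $L^2_{\rm loc}$. By convexity, the limit satisfies
$$
\|\mathcal R(t)\|_*\le2\delta(t)+Ct+\|\bar T(t)-T(t)\|_1\quad\text{for a.e. }t.
$$
Its residual has mean zero, because constants belong to $\mathcal V_N$.

For each fixed trigonometric field $\varphi$, (3.1) bounds $\frac d{dt}\int\rho v\cdot\varphi$ uniformly in $N$. Hence the limit satisfies $\sqrt\rho\,v(t)\rightharpoonup\sqrt{\rho_0}\,v_0$ as $t\downarrow0$. Inequality (3.7) then forces both strong convergence and $\delta(0+)=0$. Also $\bar T(t)$ and $T(t)$ both tend to $T_0$ in $L^1$. Lemma 3 now gives the required motion.

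### 3.4. A continuation step

Suppose a motion is given up to time $s$, with $v(s)$ a trigonometric polynomial and $\int_0^s\Lambda\le L$. Fix constants $\delta,\kappa\in(0,1]$. Let $Y$ denote the flow starting at time $s$, and let $T^\sharp$ be a smooth symmetric approximation of $T(s)$ in $L^1$. Solve (3.1) with
$$
\bar T=T^\sharp\circ Y^{-1},\qquad \ell\ \text{constant},\qquad N=\lceil C_0\ell^{-4}\rceil,
$$
until the time $s'$ at which $\int_s^{s'}(1+\Lambda)=\eta$. Here $0<\eta\le1$.

*If $\eta$ is small, depending only on $\delta$, $L$ and the datum, and $T^\sharp$ is close enough to $T(s)$, then*
$$
\|T-\bar T\|_1\le\delta/4\quad\text{on }[s,s']. \tag{3.8}
$$
Indeed, $Y$ is bi-Lipschitz with constant $e$, and Korn's inequality gives $\|\nabla Y-\mathrm{Id}\|_1\le C\eta$. By (2.1),
$$
\|T-\bar T\|_1\le C\|T(s)-T^\sharp\|_1+C_L\int|\nabla Y-\mathrm{Id}|\;(1+|F_0|^2)\circ X_s^{-1}.
$$
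The weight in the last integral is equi-integrable, with a modulus depending only on $L$ and $F_0$. This proves (3.8).

We now let $\ell\to0$. The following constants may depend on everything except $\ell$. The stopping rule bounds $\rho^{\pm1}$ and $\nabla\bar T$. Then (3.2) bounds $\|v\|_2$, and hence $\|\bar T_t\|_2$. Since $\mathcal N^2\le\mathcal NG/\delta$ and $\int_s^{s'}\mathcal N\le1$, (3.3) gives
$$
\sup_{[s,s']}(G+\mathcal N)+\int_s^{s'}\|u\|_2^2\le C.
$$

At time $s$, the function $g=(\kappa^2+|Dv|^2)^{1/2}$ is a fixed positive Lipschitz function. It exceeds $(1-1/q)\|g\|_\infty$ on a ball of radius $c/q$. Thus $(\|g\|_\infty/\|g\|_q)^q\le Cq^d$, and $\|\nabla\sigma(s)\|_\infty\le Cq^{d+1}$. Equation (3.1) then gives $\|u(s)\|_2\le Cq^{d+1}$.

Since $q=O(\log(1/\ell))$, integrating (3.4) yields $\|u\|_2^2\le C/\ell$. The last term in (3.5) therefore tends to zero. Combining (3.2), (3.5), (3.8) and $W'=\int T:Dv$, we obtain for small $\ell$
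$$
\|\mathcal R\|_*\le3\delta,\qquad \mathcal E'\le-\frac\delta4\Lambda+\delta\kappa\qquad\text{on }(s,s'). \tag{3.9}
$$

### 3.5. Proof of Proposition 2

Fix a small $\delta$ with $4C_*\delta<\varepsilon/2$. Keep the initial layer up to a small time $h$. Then apply continuation steps repeatedly, using Lemma 3 to smooth each junction. Choose the values of $\kappa$ and the smoothing errors to have arbitrarily small sum. By (3.9),
$$
\|\mathcal R\|_*\le4\delta,\qquad \mathcal E(t)+\frac\delta4\int_0^t\Lambda\le E_0+o(1)\quad(h\to0), \tag{3.10}
$$
uniformly in $t$.

We may thus use $L=4(E_0+1)/\delta$, and one fixed $\eta<\varepsilon/4$, in every step. A step shorter than $\eta/2$ lowers $\mathcal E$ by at least $\delta\eta/8$, up to the summable errors. Since $\mathcal E\ge0$, there are only finitely many such steps, so the motion is global. The bound $\int_0^\infty\Lambda<\infty$ gives $\inf\rho>0$. This proves the first assertion.

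Suppose the datum is not an equilibrium. We claim that $\liminf_{h\to0}\int_0^{\varepsilon/2}\Lambda>0$ if $\delta$ is small enough.

Otherwise, along a sequence, Korn's inequality and conservation of momentum give
$$
v\to\bar v:=\frac{\int\rho_0v_0}{\int\rho_0}\quad\text{in }L^1(0,\varepsilon/2;H^1).
$$
By Lemma 1, $(\rho,F)$ converges to $(\rho_0,F_0)(x-t\bar v)$. Test the residual with $\varphi(x-t\bar v)$, integrate in time, and pass to the limit. For a.e. $t<\varepsilon/2$,
$$
\Big|\int\rho_0(\bar v-v_0)\cdot\varphi+t\int T_0:\nabla\varphi\Big|\le4\delta t\|\varphi\|_{C^1}.
$$
Hence $v_0=\bar v$ and $|\int T_0:\nabla\varphi|\le4\delta\|\varphi\|_{C^1}$ for all $\varphi$. This is false for small $\delta$, which proves the claim.

By the claim and (3.10), we can fix $h$ so that $\mathcal E<E_0$ at the first junction after $\varepsilon/2$. That junction occurs before $3\varepsilon/4$. From there, continue with a new $\delta$ and new errors much smaller than this energy deficit, adjusting $L$ and $\eta$ accordingly. Then $\sup_{t\ge\varepsilon}e_*<E_0$. ∎

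## 4. Creating stress in thin layers

Fix a motion and an open interval $\mathcal I$ compactly contained in its time domain. Let $X$ be its flow from the left endpoint of $\mathcal I$, and let $\rho_*,B_*$ be the fields at that endpoint. Put $J=\det\nabla X$. The map $X$ is smooth. All estimates in this section are uniform in $t\in\mathcal I$. Until Proposition 7 we do not require residuals to have mean zero.

A *modification* is a flow $\tilde X=X\circ\Psi$. Here $\Psi_t$ is a smooth family of diffeomorphisms, with $\Psi_t-\mathrm{id}$ periodic and compactly supported in $t\in\mathcal I$. In case (I) it must preserve volume. The fields $\tilde\rho,\tilde F$ are transported by $\tilde X$, and
$$
\tilde v=v+(\nabla X\,w)\circ X^{-1},\qquad w=\partial_t\Psi\circ\Psi^{-1}. \tag{4.1}
$$

A symmetric field $Q\in C_c(\mathcal I;L^1)$ is *realizable at cost* $c\in C_c(\mathcal I)$ if, for all $\varepsilon>0$ and $p<\infty$, some modification satisfies:

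* **(a)** $\Psi_t=\mathrm{id}$ outside a closed set $Z$ independent of $t$, with $|Z|\le\varepsilon$, and $\det\nabla\tilde X\le(1+\varepsilon)J$;
* **(b)** $\|\tilde v-v\|_{W^{1,p}}\le\varepsilon$, and $|\partial_t^j(\tilde X-X)|\le\varepsilon$ for $j=0,1,2$;
* **(c)** $\|\operatorname{div}(\tilde T-T-Q)\|_*\le\varepsilon$ and $|\tilde W-W-c|\le\varepsilon$.

Realizability is closed under uniform limits of $(Q,c)$. If one stress is realizable for the given motion and another is realizable for every motion, then their sum is realizable and the costs add.

We use two averaging facts, as $\lambda\to\infty$ through the integers.

* **(A1)** If $f\in C(\bar{\mathcal I};L^1)$ and $\Phi(y,t,z)$ is continuous and periodic in $y,z$, then $\int f\,\Phi(y,t,\lambda y)\,dy\to\iint f\,\Phi\,dz\,dy$.
* **(A2)** Let $n\in\mathbb Z^d\setminus\{0\}$ and $\theta=n\cdot X^{-1}$. Let $A(x,t,\zeta)$ be a smooth symmetric matrix, 1-periodic in $\zeta$, with $A\nabla\theta=0$. Then $\operatorname{div}[A(x,t,\lambda\theta)]\to\operatorname{div}\int_0^1A\,d\zeta$ in $\|\cdot\|_*$.

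The first is standard periodic averaging. In the second, the divergence equals $(\operatorname{div}_xA)(x,t,\lambda\theta)$. This is bounded and converges weakly, so (N3) applies.

### 4.1. Tension

**Lemma 5.** Every positive semidefinite $Q\in C_c(\mathcal I;L^1)$ is realizable at cost $\frac12\int\operatorname{tr}Q$.

*Proof.* **Step 1: reduction to one direction.** Write
$$
X_\sharp\Xi=(J^{-1}\nabla X\,\Xi\,\nabla X^\top)\circ X^{-1},\qquad \hat k=k/|k|.
$$
Call $X_\sharp(f\,\hat k\otimes\hat k)$ *elementary* if $k\in\mathbb Z^d\setminus\{0\}$, $0\le f\in C_c(\mathcal I;L^1)$, and $f=0$ wherever $B_*^\top k=0$.

Finite sums of elementary stresses approximate $Q$. To see this, approximate $X_\sharp^{-1}Q$ by sums of terms $\chi(t)1_E(y)\,\xi\otimes\xi$ with $\chi\ge0$ and $|\xi|=1$. Near each $\xi$ choose $d$ linearly independent rational directions. Since $B_*\ne0$ a.e., we can partition $E$ so that on each part one of these directions is not annihilated by $B_*^\top$.

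It suffices to realize one elementary stress. Indeed, afterwards $\tilde X=X$ off $Z$. Multiplying the remaining coefficients by $1_{Z^c}$ makes the remaining terms elementary for $\tilde X$, and changes them arbitrarily little in $C_tL^1$.

So let $Q=X_\sharp(f\,\hat k\otimes\hat k)$. Choose nonnegative $\alpha,f^\sharp\in C_c^\infty(\mathbb T\times\mathcal I)$ such that both $\alpha^2|B_*^\top\hat k|^2$ and $f^\sharp$ are as close to $f$ in $C_tL^1$ as required. This is possible because smooth functions are dense in $L^2(|B_*^\top\hat k|^2dy)$.

Fix an integer $m>p$. The remaining parameters are chosen in the order $M,\vartheta,N,\lambda$.

**Step 2: alternating shears.** Let $M$ be large and $\mu=M^{-4m}$. In $\mathbb R^2/\mathbb Z^2$ let $\Sigma=\{0<\zeta_2<\mu\}$.

For small $\vartheta$, choose a smooth 1-periodic function $h$ with $|h''|\le1$, and with $|h''|=1$ off a set of measure $\vartheta$. Choose a cutoff $\chi\in C_c^\infty((0,\mu);[0,1])$ equal to one on $[\vartheta,\mu-\vartheta]$. Put
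$$
H_i=N^{-2}\chi(\zeta_2)h(N\zeta_i),\qquad V_i=(\partial_2H_i,-\partial_1H_i),\qquad i=1,2.
$$
For large integers $N$ we have $|\nabla V_i|\le2$ and $|V_i|=O(1/N)$.

The flows $\phi_i^s$ of $V_i$ preserve area and are the identity off $\Sigma$. They are exact shears along trajectories that stay where $\chi=1$. Hence, for $|s|\le M(1+\|\alpha\|_\infty)$ and large $N$,
$$
\nabla\phi_1^s=\mathrm{Id}\pm s\,e_2\otimes e_1,\qquad \nabla\phi_2^s=\mathrm{Id}\pm s\,e_1\otimes e_2 \tag{4.2}
$$
on $\Sigma$, except on a set of measure $O(\vartheta)$. The signs depend on the point. Everywhere, $|\nabla\phi_i^s|\le Ce^{2|s|}$.

Define a smooth isotopy $\phi_t$, $t\in\mathcal I$, as follows. Before the time support of $\alpha$, run successively through the $2m-1$ flows $\phi_1,\phi_2,\dots,\phi_1$, each for flow time $M$. Remain constant on an interval containing that support. Then retrace the path to the identity. The velocity of this isotopy is $M(\tau_1(t)V_1+\tau_2(t)V_2)$, with $\tau_1,\tau_2$ independent of $M$.

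Put $\psi=\phi_2^{M\alpha(y,t)}\circ\phi_t$, regarding $(y,t)$ as parameters. Multiplying the matrices (4.2) gives
$$
\nabla\psi=\pm\alpha M^{2m}e_1\otimes e_1+O(M^{2m-1})
$$
on $\Sigma$, off a set of measure $O(\vartheta)$. On the exceptional set $\nabla\psi$ is bounded independently of $\vartheta$. Choosing $\vartheta$ small after $M$, we get
$$
\Gamma:=\nabla\psi\circ\psi^{-1}=\mathrm{Id}\pm\alpha\mu^{-1/2}1_\Sigma\,e_1\otimes e_1+O_{L^2(d\zeta)}(1/M). \tag{4.3}
$$

Choose $n\in\mathbb Z^d\setminus\{0\}$ orthogonal to $k$. Lift the construction to $\mathbb T$ through the measure-preserving map $\zeta=(k\cdot z,n\cdot z)$. The lifted fields are
$$
V_i=\Omega\nabla_zH_i,\qquad \Omega=\frac{k\otimes n-n\otimes k}{|k|^2|n|^2},
$$
and $e_1\otimes e_1$ becomes $\hat k\otimes\hat k$ in (4.3).

Let $g\ge0$ be smooth and 1-periodic, supported in $(0,\mu)$ modulo one, with mean one and $\|g-\mu^{-1}1_{(0,\mu)}\|_1\le1/M$. Since $\mu^{-1/2}1_\Sigma$ has $L^2$ norm one and $L^1$ norm $\mu^{1/2}$, (4.3) implies
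$$
\int_{\mathbb T}\sup_{|\Xi|\le1}\Big|\Gamma\Xi\Gamma^\top-\Xi-\alpha^2(\hat k\cdot\Xi\hat k)\,g(n\cdot z)\,\hat k\otimes\hat k\Big|\,dz\le\frac CM. \tag{4.4}
$$

**Step 3: insertion into the flow.** For each $t$, let $\Theta_t$ be the time-one map of the divergence-free field
$$
\lambda^{-2}\,\Omega\nabla_y\big[M\alpha(y,t)H_2(\lambda y)\big].
$$
Set $\Psi_t(y)=\Theta_t(\lambda^{-1}\phi_t(\lambda y))$. This map preserves volume. It is the identity off $Z=\{\lambda n\cdot y\in[0,\mu]\bmod1\}$, which has measure $\mu$.

In the variable $z=\lambda y$, at bounded distance from $\lambda y_0$, the field above equals $M\alpha(y_0,t)V_2(z)+O(1/\lambda)$, together with its derivatives in $(z,t)$. Smooth dependence for ODEs gives
$$
\partial_t^j(\Psi-\mathrm{id})=O(1/\lambda),\qquad \nabla\Psi\circ\Psi^{-1}=\Gamma(y,t,\lambda y)+O(1/\lambda).
$$
At each time only one of $\Theta_t$ and $\phi_t$ is moving. When $\Theta_t$ moves, its velocity gradient is $M\alpha_t\nabla V_2(\lambda y)+O(1/\lambda)$. Thus $|\nabla w|\le CM1_Z+O(1/\lambda)$ at all times, and
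$$
\|w\|_{W^{1,p}}\le CM^{1-4m/p}+O(1/\lambda).
$$
Here $C$ is independent of $M,\vartheta,N,\lambda$. With (4.1), this proves (a) and (b).

The new fields are
$$
\tilde\rho\circ X=J^{-1}\rho_*\circ\Psi^{-1},\qquad \tilde B\circ X=J^{-1/2}\nabla X\,(\nabla\Psi\,B_*)\circ\Psi^{-1}.
$$
As $\lambda\to\infty$, we have $\rho_*\circ\Psi^{-1}\to\rho_*$ in every $L^s$, $s<\infty$, and $B_*\circ\Psi^{-1}\to B_*$ in $L^2$. Apply (A1) and (4.4) with $\Xi=B_*B_*^\top$. This gives
$$
\limsup_{\lambda\to\infty}\big\|\tilde T-T-X_\sharp\big(f^\sharp g(\lambda n\cdot y)\,\hat k\otimes\hat k\big)\big\|_1
\le C_X\big\|\alpha^2|B_*^\top\hat k|^2-f^\sharp\big\|_1+\frac CM,
$$
where $C_X$ depends only on $X$. The right side is arbitrarily small.

The tensor $X_\sharp(\hat k\otimes\hat k)$ annihilates $\nabla\theta$, because $k\cdot n=0$. So (A2) gives the first part of (c). Since $\tilde W-W=\frac12\int\operatorname{tr}(\tilde T-T)+o(1)$, (A1) gives the second. ∎

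### 4.2. Pressure

**Lemma 6.** There is a constant $c_0=c_0(d,\gamma)\ge0$ such that, for every $0\le f\in C_c(\mathcal I;L^1)$, the stress $-f\,\mathrm{Id}$ is realizable at cost $c_0\int f$.

*Proof.* In case (I), take $\Psi=\mathrm{id}$ and $c_0=0$.

In case (C), fix $n\in\mathbb Z^d\setminus\{0\}$ and put $\theta=n\cdot X^{-1}$ and $\xi=\nabla\theta/|\nabla\theta|$. We first realize
$$
-f(\mathrm{Id}-\xi\otimes\xi)\quad\text{at cost}\quad c_1\int f,\qquad c_1=\frac1{\gamma-1}+\frac12. \tag{4.5}
$$
We may assume $f$ is smooth. Let $f_*=J\,(f\circ X)$ and fix $m>p$. Choose $0\le\alpha\in C_c^\infty(\mathbb T\times\mathcal I)$ with $\rho_*^\gamma J^{1-\gamma}\alpha^{4m}$ close to $f_*$ in $C_tL^1$. Let $\mu=M^{-4m}$ and $g$ be as before.

Take a smooth 1-periodic function $h$, supported in $(0,2\sqrt\mu)$ modulo one, with $-1\le h'\le2\sqrt\mu$. We require $h'\ge0$ off $(0,\mu)$, and $h'=-1$ on $(0,\mu)$ except on a set of measure $\vartheta$. Put
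$$
s=1-(1+M\alpha)^{-4m/(\gamma-1)},\qquad \Psi_t(y)=y+\lambda^{-1}s(y,t)\,h(\lambda n\cdot y)\frac n{|n|^2}.
$$
Then $\nabla\Psi=\mathrm{Id}+sh'\,\hat n\otimes\hat n+O(1/\lambda)$, and $0<1-s\le1+sh'\le1+2\sqrt\mu$. For large $\lambda$, $\Psi_t$ is increasing along each line parallel to $n$, so it is a diffeomorphism. It equals the identity off a set $Z$ of measure $2\sqrt\mu$. On $Z$,
$$
|\nabla w|\circ\Psi\le\frac{|s_t|}{1-s}+O(1/\lambda)\le CM+O(1/\lambda).
$$
Hence $\|w\|_{W^{1,p}}\le CM^{1-2m/p}+O(1/\lambda)$, and (a) and (b) hold.

Since $\nabla\Psi$ is bounded independently of $M$, we have $\|\tilde B-B\|_2^2\le C\int_Z|B_*|^2$, which is small. For small $\vartheta$, the definition of $s$ gives
$$
\int_0^{2\sqrt\mu}\big|(1+sh')^{1-\gamma}-\alpha^{4m}g\big|\,d\zeta\le C/M.
$$
Define $\pi\ge0$ by $(\pi\circ\tilde X)\det\nabla\tilde X=f_*\,g(\lambda n\cdot y)$. Compare this with
$$
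(\tilde\rho^\gamma\circ\tilde X)\det\nabla\tilde X=\rho_*^\gamma(\det\nabla\tilde X)^{1-\gamma}.
$$
By (A1), $\tilde\rho^\gamma-\pi$ is arbitrarily small in $L^1(X(Z))$. So is $\rho^\gamma$. Off $X(Z)$ we have $\tilde\rho=\rho$ and $\pi=0$. Therefore
$$
\|\tilde\rho^\gamma-\rho^\gamma-\pi\|_1\ \text{is arbitrarily small},\qquad \int\pi\to\int f.
$$

Let $\psi(\zeta)=\zeta+sh(\zeta)$. Since $\lambda\theta\circ\tilde X=\psi(\lambda n\cdot y)$, we have
$$
\pi=\Pi(x,t,\lambda\theta)+O(1/\lambda),\qquad \Pi=f\cdot\big[(g/\psi')\circ\psi^{-1}\big],
$$
with $s$ evaluated at $X^{-1}(x)$. The function $\Pi$ is smooth, and its mean in $\zeta$ is $f$.

Now apply Lemma 5 to the modified motion with $Q=\pi\,\xi\otimes\xi$. The two modifications together produce $-\pi(\mathrm{Id}-\xi\otimes\xi)$ at cost $c_1\int\pi$, up to arbitrarily small errors in (c). This tensor annihilates $\nabla\theta$. So (A2) proves (4.5).

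Finite sums of the stresses (4.5) are realizable, by cutting off on the exceptional sets as in Step 1 of Lemma 5. The approximation argument of that step, applied to $f\,\nabla X^\top\nabla X$, also approximates $f\,\mathrm{Id}$ by sums $\sum f_i\,\xi_i\otimes\xi_i$ with $f_i\ge0$ and $\xi_i$ of the above form. Taking traces shows that $\sum f_i$ approximates $d\cdot f$. Hence $\sum f_i(\mathrm{Id}-\xi_i\otimes\xi_i)$ approximates $(d-1)f\,\mathrm{Id}$. The lemma follows with $c_0=c_1d/(d-1)$. ∎

### 4.3. Reducing the residual

**Proposition 7.** There is a constant $C_*=C_*(d,\gamma)$ with the following property. Given a motion, let $\mathcal G\in C(\bar{\mathcal I})$ satisfy $\mathcal G>C_*\|\mathcal R\|_*$, and let $\chi\in C_c(\mathcal I;[0,1])$. For every $\varepsilon>0$ and $2\le p<\infty$ there is a motion, equal to the given one outside $\mathcal I$, such that at all times
$$
\|\tilde{\mathcal R}-(1-\chi)\mathcal R\|_*\le\varepsilon,\qquad |\tilde{\mathcal E}-\mathcal E-\chi\mathcal G|\le\varepsilon,
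$$
$$
\|\tilde v-v\|_{W^{1,p}}+\|\tilde U-U\|_1\le\varepsilon,\qquad \|\tilde U-U\|_2\le\sqrt{\chi\mathcal G}+\varepsilon,\qquad \inf\tilde\rho\ge(1-\varepsilon)\inf\rho .
$$

*Proof.* Below, $o(1)$ denotes errors that can be made arbitrarily small. By (N2) and a partition of unity in time, choose a symmetric $R\in C(\bar{\mathcal I};L^1)$ with
$$
\|\operatorname{div}R-\mathcal R\|_*=o(1),\qquad \|R\|_1\le C\|\mathcal R\|_*+o(1).
$$
Write $\chi R=\chi(R+|R|\mathrm{Id})-\chi|R|\mathrm{Id}$. By Lemmas 5 and 6, $\chi R$ is realizable at a cost at most $C\chi\|R\|_1$. This is at most $\chi\mathcal G$ if $C_*$ is large. Adding a nonnegative, spatially constant multiple of $\mathrm{Id}$ makes the cost exactly $\chi\mathcal G$ without changing the divergence.

Take a modification realizing this stress. Against a test field $\varphi$, the change of $\rho\dot v$ is
$$
\int\rho_*\big(\tilde X_{tt}\cdot\varphi\circ\tilde X-X_{tt}\cdot\varphi\circ X\big)=o(1).
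$$
This change is also bounded in $L^1$, so it is $o(1)$ in $\|\cdot\|_*$ by (N3). Together with (b) and (c), this gives the residual estimate.

Off the small set $X(Z)$, the fields $\rho$ and $B$ are unchanged. The set $X(Z)$ carries the small mass $\int_Z\rho_*$, and $\tilde v$ is bounded. So the kinetic component of $U$ changes by $o(1)$ in $L^2$. By (c), the new stored energy in $X(Z)$ is $\chi\mathcal G+o(1)$, while the old one is $o(1)$. These facts and (b) give the estimates for $\mathcal E$ and $U$, the $L^1$ estimate following from Cauchy–Schwarz. The density bound follows from (a).

Finally, recentre with $b=-\int\rho_*(\tilde X-X)\big/\int\rho_*$. This function is supported in $\mathcal I$ and is $o(1)$ in $C^2$. It restores the total momentum and preserves all the estimates. ∎

## 5. Proofs of the theorems

Let $e\in C([0,\infty))$ with $e(0)=\|U_0\|_2^2$. A *subsolution for $e$* is a motion on $(0,\infty)$, starting from $U_0$, with $\inf\rho>0$, whose margin
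$$
\mathcal M=e-\mathcal E-C_*\|\mathcal R\|_*
$$
satisfies $\inf_{t\ge s}\mathcal M>0$ for every $s>0$. Here $U_0$ need not belong to $\mathcal D$.

**Proposition 8.** If a subsolution for $e$ exists, then $U_0$ has infinitely many global weak solutions with $\mathcal E=e$ and $v\in C((0,\infty);W^{1,p})$ for all $p<\infty$.

*Proof.* Apply Proposition 7 with $\mathcal G=e-\mathcal E$ and $\max\chi<1$. Before $\mathcal I$ the margin is unchanged. From then on it is at least $(1-\chi)\mathcal M-(1+C_*)\varepsilon$. For small $\varepsilon$ we therefore obtain another subsolution.

Iterate this operation. At step $j$ take $p=j+3$ and a sufficiently small error $\varepsilon_j\le2^{-j}\varepsilon_0$. Take $\chi$ so close to one on $K_j=[1/j,j]$ that
$$
C_*\|\mathcal R_{j+1}\|_*<e-\mathcal E_{j+1}\le4^{-j}\quad\text{on }K_j.
$$
Then $\|U_{j+2}-U_{j+1}\|_2\le2^{-j}+\varepsilon_{j+1}$ on $K_j$.

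Consequently $U_j$ converges in $C_{\rm loc}((0,\infty);L^2)$, and in $L^1$ uniformly on $(0,\infty)$. The differences $v_j-v_1$ converge in every $W^{1,p}$, uniformly in time. The densities have a common positive lower bound, so $F_j$ also converges in $C_{\rm loc}((0,\infty);L^2)$.

Every term of (1.1) passes to the limit, and $\mathcal R_j\to0$. The limit therefore solves (1.1) and has $\mathcal E=e$. Uniform convergence in $L^1$ gives $U(t)\to U_0$ in $L^1$ as $t\downarrow0$. Since $\|U(t)\|_2^2\le e(t)\to\|U_0\|_2^2$, this convergence is strong in $L^2$.

Because $\varepsilon_0$ is arbitrary, the velocity of every subsolution for $e$ is a uniform limit of velocities of such solutions. There are infinitely many subsolution velocities: on a compact time interval, compose the flow with
$$
y\mapsto y+s\chi(t)\sin(2\pi y_2)e_1,
$$
where $\chi\ne0$ is a smooth cutoff, and recentre. The margin depends continuously on $s$, uniformly in time, so all small $s$ give distinct subsolutions. Hence the set of solutions cannot be finite. ∎

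**Proof of Theorem A.** If the datum is an equilibrium, its translation with velocity $v_0$ is a solution with $\mathcal E\equiv E_0$.

Otherwise apply Proposition 2 with $\varepsilon/2$ and the constant $C_*$ of Proposition 7. Choose a continuous function $e$ with
$$
e(0)=E_0,\qquad E_0\le e\le E_0+\varepsilon,\qquad e>e_*\ \text{on }(0,\infty),\qquad e=E_0\ \text{on }[\varepsilon,\infty).
$$
The motion is a subsolution for $e$, and Proposition 8 applies. ∎

**Proof of Theorem B.** For a small $\eta>0$, Proposition 2 gives a motion with $e_*\le E_0+\eta$. Choose $t_1>0$ so small that
$$
\|U(t_1)-U_0\|_2\le\eta,\qquad \mathcal E(t_1)\ge E_0-\eta.
$$
The motion is a subsolution for some $e$ that equals $E_0+2\eta$ on $[t_1,\infty)$. Its gap $\mathcal G=e-\mathcal E$ satisfies $\mathcal G(t_1)\le3\eta$.

Apply Proposition 7 successively on the intervals $(t_1-r_j,t_1+r_j)$, where $r_j=2^{-j}t_1$, with $\chi(t_1)=\max\chi=7/8$. Choose the errors with sum at most $\eta$, and small enough that:

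1. every iterate is a subsolution for $e$;
2. the gap at $t_1$ decreases by a factor of at least four at each step;
3. for each $i\le j$, step $j$ lowers the margin on $[t_1+r_i,\infty)$ by less than $2^{-j-1}$ times its infimum there before step $i$.

The states at $t_1$ then converge in $L^2$ to some $U_1$, with
$$
\|U_1-U_0\|_2\le2\sqrt{3\eta}+2\eta.
$$
On each interval $[t_1+r_i,\infty)$ the iterates are eventually constant. They therefore define a motion on $(t_1,\infty)$ with $\inf\rho>0$. By condition 3, its margin is bounded below on each of these intervals.

The dissipation integrals converge, and the limiting gap at $t_1$ is zero. Hence the limiting margin at $t>t_1$ equals
$$
\|U_1\|_2^2-\|U(t)\|_2^2-\int_{t_1}^ta(v,v)-C_*\|\mathcal R(t)\|_* .
$$
In particular $\|U(t)\|_2\le\|U_1\|_2$. The iterates converge in $L^1$ uniformly in time, so $U(t)\to U_1$ in $L^1$ as $t\downarrow t_1$, and therefore in $L^2$.

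After shifting time by $t_1$, this motion is a subsolution starting from $U_1$ for the constant function $\|U_1\|_2^2$. Take $\eta$ small and apply Proposition 8. ∎
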